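# Unitary monodromy of generalized braid groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be the braid group of a finite complex reflection group. We construct a rational, convergent morphism from $B$ to the associated algebra of infinitesimal braids. By analytic continuation it identifies the infinitesimally unitary representations with *all* the unitary representations of $B$ whose local exponents lie in an explicit range, independent of the dimension. This range is optimal for every irreducible Coxeter group, except possibly $A_4$, $B_3$ and the even dihedral groups. The proof is case-free and applies to all central hyperplane arrangements.

**MSC 2020.** 20F36, 32S22, 32G34, 20C08.
**Keywords.** Artin groups, monodromy, associators, unitary representations.

## 0. Introduction

Let $W\subset GL(V)$ be a finite complex reflection group, $\mathcal H$ its set of reflecting hyperplanes, $X$ their complement, and $B=\pi_1(X/W)$. The holonomy Lie algebra $\mathfrak g$ of $X$ has one generator $t_H$ for each $H\in\mathcal H$. The algebra of infinitesimal braids is $\mathfrak B[k]=kW\ltimes \mathsf U\mathfrak g[k]$, with completion $\mathfrak B(k)$. In [M1], Marin proposed to study the representations of $B$ through morphisms $\Phi:B\to W\ltimes\exp\mathfrak g(k)$ which lift $B\to W$ and satisfy the following.

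**Fundamental condition.** If $\sigma$ is a braided reflection around $H$, whose image $s_H\in W$ has order $e_H$, then $\Phi(\sigma)$ is conjugate to $s_H\exp(t_H/e_H)$ under $\exp\mathfrak g(k)$.

Iterated integrals give such a morphism over $\mathbb C$. Rational ones were obtained by Drinfeld for the symmetric groups [Dr], by Enriquez for $G(d,1,n)$ [En], and by Marin for the dihedral groups [M1]. Their existence in general is, up to normalization, Conjecture 1 of [M2].

A main motivation is unitarity. If $\Phi$ is real, and $\rho$ is a representation of $\mathfrak B[\mathbb C]$ with $\rho(W)$ unitary and the $\rho(t_H)$ skew-Hermitian, then $\rho\circ\Phi$ is formally unitary. Two questions arise from [M1]. It is observed there that the known unitary structures have an infinitesimal origin: which unitary representations have one? It is also shown that a real $\Phi$ cannot converge everywhere, because Hecke algebra representations cease to be unitarizable: can one get as far as this obstruction?

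To answer both, take a $W$-invariant family $I$ of intervals $I_H=[a_H,b_H]\ni0$. For a flat $Z$, that is, an intersection of hyperplanes of $\mathcal H$, put
$$I_Z=[a_Z,b_Z]=\sum_{H\supset Z}I_H,\qquad \theta_Z=b_Z-a_Z .$$
We call $I$ **admissible** if
$$\theta_Z<\operatorname{codim}Z\ \text{ for every flat }Z\ne V,\qquad\text{and}\qquad \theta_Z<1\ \text{ when }\operatorname{codim}Z=2 .$$
For a fixed dimension $N$ we consider two compact spaces.

- $\mathcal U_I$ consists of the representations $R:B\to U_N$ such that each meridian around $H$ has its spectrum in $\exp(2\pi iI_H)$.
- $\mathcal V_I$ consists of the representations $\rho:\mathfrak B[\mathbb C]\to M_N(\mathbb C)$ such that $\rho(W)\subset U_N$ and $\rho(t_H)$ is skew-Hermitian with spectrum in $2\pi iI_H$.

We write $\rho_u$ for the representation obtained from $\rho$ by multiplying each $\rho(t_H)$ by $u$.

**Theorem.** *There is a morphism $\Phi:B\to W\ltimes\exp\mathfrak g(\mathbb Q)$ which satisfies the fundamental condition, whose values are convergent series, and which has the following properties for every admissible $I$ and every $N$.*

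1. *For $\rho\in\mathcal V_I$, the germ $u\mapsto\rho_u\circ\Phi$ extends to a real-analytic path $[0,1]\to\mathcal U_I$.*
2. *Its endpoint $\widehat\Phi(\rho)$ defines a $U_N$-equivariant homeomorphism $\widehat\Phi:\mathcal V_I\to\mathcal U_I$.*

Thus every $R\in\mathcal U_I$ deforms, through unitary representations, to a representation of $W$. By equivariance $\rho$ and $\widehat\Phi(\rho)$ have the same commutant, so irreducible representations correspond.

Suppose $W$ is an irreducible Coxeter group of rank at least 2, with Coxeter number $h$ and largest label $m$. Intervals of a common length $\theta$ are admissible exactly when
$$\theta<\min(2/h,\ 1/m).$$
Apart from the dihedral types and $A_3,A_4,B_3$, this reads $\theta<2/h$, which is precisely the Hecke obstruction. For instance, for $n\geq6$ the theorem describes all finite-dimensional unitary representations of the braid group on $n$ strands in which the spectrum of $\sigma_1^2$ lies in an arc through 1 of length less than $4\pi/n$. The description fails at length $4\pi/n$. Optimality is proved in the appendix. We do not determine the best range for $A_4$, $B_3$, the even dihedral groups or the non-real groups. In (1) we claim continuation along the segment, not convergence on the unit disc.

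The main step (Section 2) is a Riemann–Hilbert theorem: every $R\in\mathcal U_I$ is the monodromy of a unique connection with constant residues and exponents in $I$. Results of this kind near the trivial representation go back to Aomoto and Hain [Ao, Ha]. For the punctured sphere with small weights, the additive and multiplicative moduli spaces were compared by Jeffrey and Hitchin [Je, Hi]. Conditions like $\theta_Z<\operatorname{codim}Z$ govern the unitary Dunkl systems of [CHL]; see also [dBP]. Those works concern connections on the tangent bundle.

Our proof uses $L^2$ extension from the diagonal, an idea taken from the subadditivity theorem of Demailly, Ein and Lazarsfeld [DEL]. The use of logarithmic extensions in §2.3 follows [ESV]. In Section 3 we encode morphisms by Euler derivations, as Drinfeld does, and linearize these by Poincaré's method. In Section 4 we integrate an Euler derivation on $\mathcal U_I$.

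**General conventions.** Fields have characteristic 0 and representations are finite-dimensional. We only use that $\mathcal H$ is a nonempty finite set of linear hyperplanes, permuted by a finite group $W\subset GL(V)$ which acts freely on $X$. The case $W=1$ gives the theorem for an arbitrary central arrangement. Adding a trivial summand to $V$, we assume $\dim V\ge3$.

## 1. Generalities

### 1.1. Definitions

Write $H=\operatorname{Ker}\alpha_H$, and let $p:B\to W$ be the projection, with kernel $P=\pi_1(X)$. The group $B$ acts on the universal cover $\tilde X$, in which we fix a point $\tilde x$ above $x\in X$.

The pointwise stabilizer of $H$ is cyclic of some order $e_H\geq1$. Let $s_H$ be its generator of determinant $\exp(2\pi i/e_H)$. A braided reflection $\sigma$ around $H$ is a lift of $s_H$ which turns through the angle $2\pi/e_H$ near a generic point of $H$ [BMR]. The meridians $\sigma^{e_H}$ generate $P$.

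Multiplication by $e^\zeta$ lifts to an action $y\mapsto\zeta\cdot y$ of $\mathbb C$ on $\tilde X$, in which $2\pi i$ acts as a central element $c$ of $B$. A function $v$ on $\tilde X$ has *degree* $d$ if $v(\zeta\cdot y)=e^{d\zeta}v(y)$.

### 1.2. The algebra of infinitesimal braids

Put $t_Z=\sum_{H\supset Z}t_H$. The relations of $\mathfrak g$ are $[t_H,t_Z]=0$ for $H\supset Z$ and $\operatorname{codim}Z=2$. They express the flatness of
$$\Omega=\frac1{2\pi i}\sum_H t_H\,d\log\alpha_H .$$
We grade the Hopf algebra $\mathfrak B[k]$ by $\deg t_H=1$ and $\deg w=0$. Let $\partial$ be the derivation which multiplies by the degree, and $S$ the antipode.

Give each homogeneous component of $\mathfrak B[\mathbb C]$ the quotient of the $\ell^1$ norm on the monomials $t_{H_1}\cdots t_{H_k}w$. This norm is submultiplicative. The *radius* of a series $\sum a_k$ is that of $\sum\|a_k\|z^k$, and the series is *convergent* if its radius is positive. It can be evaluated at $\rho$ when all the $\|\rho(t_H)\|$ are less than its radius.

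For a representation $\rho$ put $A_Z=\rho(t_Z)/2\pi i$. We say that $\rho$ has *type $I$* if each $A_H$ has its spectrum in $I_H$. If $\rho\in\mathcal V_I$, then
$$\rho(\bar a)=\rho(Sa)^*,\tag{1}$$
where the bar conjugates the coefficients.

### 1.3. Monodromy and completions

Let $G:\tilde X\to\exp\mathfrak g(\mathbb C)$ solve $dG=G\Omega$ with $G(\tilde x)=1$. The formula
$$G(gy)=M(g)\,G(y)\,p(g)^{-1}\tag{2}$$
defines the transcendental morphism $M:B\to W\ltimes\exp\mathfrak g(\mathbb C)$. Its values have infinite radius, so $M_\rho=\rho\circ M$ is defined for every $\rho$. It satisfies the fundamental condition, as one sees from the normalized solution $\alpha_H^{t_H/2\pi i}(1+O(\alpha_H))$ on an $s_H$-stable disc transverse to $H$; see [M1, Appendix 1] and [M3, §2].

Let $\widehat{kB}$ be the completion of $kB$ with respect to the kernel of $kB\to kW$. By the theorem of Chen and Kohno [Ko], $M$ induces an isomorphism of filtered Hopf algebras $\widehat{\mathbb CB}\to\mathfrak B(\mathbb C)$. On the associated graded algebras it sends $g$ to $p(g)$, and $\gamma-1$ to $t_H$ for a meridian $\gamma$ around $H$. Hence it identifies $\operatorname{gr}\widehat{\mathbb QB}$ with $\mathfrak B[\mathbb Q]$.

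## 2. The transcendental morphism

Throughout this section $I$ is admissible and $R\in\mathcal U_I$.

### 2.1. Regular sections

A *section* is a holomorphic column vector $v$ on $\tilde X$ with $v(gy)=R(g)v(y)$ for $g\in P$. A *cosection* is a holomorphic row vector $v'$ with $v'(gy)=v'(y)R(g)^{-1}$. Near a point lying on the single hyperplane $H$, the local monodromy is $e^{2\pi i\Lambda}$, where $\Lambda$ is Hermitian with spectrum in $I_H$. We can then write
$$v=\alpha_H^{\Lambda}v_0,\qquad v'=v_0'\,\alpha_H^{-\Lambda}$$
with $v_0,v'_0$ single-valued. We call $v$ (resp. $v'$) *regular* if $v_0$ (resp. $v_0'$) is holomorphic at all such points.

**Lemma 1.** *Let $v$ be a regular section and $v'$ a regular cosection. Locally on $V$,*
$$|v|\le C\prod_H|\alpha_H|^{a_H},\qquad |v'|\le C\prod_H|\alpha_H|^{-b_H},\tag{3}$$
*and $v'v$ is entire. Suppose that $v$ and $v'$ have degrees $d$ and $-d'$, with $d\le d'$. Then $v'v$ is constant, and $v'dv=\sum r_H\,d\log\alpha_H$ with constants $r_H$. If $d<d'$, both vanish.*

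*Proof.* Since $R$ is unitary, $\log|v|-\sum a_H\log|\alpha_H|$ is a plurisubharmonic function on $X$. It is bounded above near the smooth points of $\bigcup H$. It therefore extends across these points, and then across the remaining set of codimension 2. In particular it is locally bounded above on $V$. The same argument applies to $v'$, and (3) follows.

The local expressions
$$v'v=v_0'v_0,\qquad v'dv=v_0'\Lambda v_0\,d\log\alpha_H+v_0'dv_0$$
and Hartogs' theorem show that $v'v$ is entire. They also show that $v'dv$ has a residue $r_H$, holomorphic on $H$ away from the other hyperplanes.

Let $Z\subset H$ be a flat of codimension 2 in $V$. Take a point of $H$ near a generic point of $Z$, at distance $\varepsilon$ from $Z$. Compute $r_H$ there by integrating over a transverse circle whose radius is a small fixed multiple of $\varepsilon$. On this circle, (3) and Cauchy's inequality give $|v'|=O(\varepsilon^{-b_Z})$ and $|dv|=O(\varepsilon^{a_Z-1})$. Hence $r_H=O(\varepsilon^{-\theta_Z})$. As $\theta_Z<1$, the singularity is removable, and $r_H$ is entire on $H$.

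In the homogeneous case $v'v$ and $r_H$ have degree $d-d'\le0$. They are therefore constant, and zero if $d<d'$. Finally, $v'dv-\sum r_H\,d\log\alpha_H$ is a holomorphic 1-form on $V$ of degree $\le0$, so it vanishes. ∎

**Lemma 2.** *The function $\prod|\alpha_H|^{-2\theta_H}$ is locally integrable on $V$.*

*Proof.* Consider a region in which the $|\alpha_H|$ are in a fixed increasing order. Select greedily in this order a maximal independent family $y_1,\dots,y_r$ of the $\alpha_H$. Put $Z_k=\{y_1=\dots=y_k=0\}$ and $\theta_{Z_0}=0$. If $H$ contains $Z_k$ but not $Z_{k-1}$, then $|\alpha_H|\ge|y_k|$. So the function is at most $\prod_k|y_k|^{-2(\theta_{Z_k}-\theta_{Z_{k-1}})}$. Integrate successively over $|y_1|\le\dots\le|y_r|\le C$. The $k$-th integral converges because $\theta_{Z_k}<k$. ∎

### 2.2. The Riemann–Hilbert problem

We use the Ohsawa–Takegoshi theorem for vector bundles [OT, Oh] in the following form. *Let $O\subset\mathbb C^n$ be a bounded pseudoconvex domain, $L$ a complex linear subspace, and $\mathcal E$ a Hermitian holomorphic bundle on $O$ with zero curvature. Then every $L^2$ holomorphic section of $\mathcal E$ on $O\cap L$ extends to an $L^2$ holomorphic section on $O$.*

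**Proposition 1.** *There is a unique representation $\rho$ of type $I$ with $M_\rho=R$. For each flat $Z$, the eigenvalues of $A_Z$ have their real parts in $I_Z$.*

*Proof.* For existence we may assume $R$ irreducible, so that $R(c)=e^{2\pi i\lambda}$ is scalar.

*Extension of the identity.* Let $X_1$ be the intersection of $X$ with a ball centred at 0. On the pseudoconvex domain $X_1\times X_1$, consider the flat bundle whose sections are the matrices $K(y,z)$ with $K(gy,g'z)=R(g)K(y,z)R(g')^{-1}$ for $g,g'\in P$. The metric
$$\operatorname{tr}(KK^*)\prod_H|\alpha_H(y)|^{-2b_H}|\alpha_H(z)|^{2a_H}$$
has zero curvature. By Lemma 2 the identity is an $L^2$ section on the diagonal. Extend it to an $L^2$ section $K$.

We may average $K$ under simultaneous rotation of $y$ and $z$. Then take its Fourier expansion under rotation of $y$ alone. We obtain $L^2$ sections $K_d$ of bidegree $(d,-d)$, for $d\in\lambda+\mathbb Z$. They extend to $X\times X$ by homogeneity, and
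$$\sum_dK_d(y,y)=1.\tag{4}$$

By the mean value inequality, each column $v$ of $K_d(\cdot,z)$ is locally $L^2$ for the weight $\prod|\alpha_H|^{-2b_H}$. Let $\mu\in I_H$ be an eigenvalue of $\Lambda$. A term $\alpha_H^{\mu+k}$, with $k\in\mathbb Z$, can occur in the expansion of $v$ only if $\mu+k-b_H>-1$, which forces $k\geq0$. So $v$ is regular. Likewise the rows of $K_d(y,\cdot)$ are regular. By (3), only finitely many $K_d$ are nonzero.

*The sections of lowest degree.* By (3) and (4) there is a least degree $d$ for which the space $\Gamma$ of regular sections of degree $d$ is nonzero. Then $K_{d'}=0$ for $d'<d$. Let $v\in\Gamma$, and apply Lemma 1 in the variable $z$. For $d'>d$, both $K_{d'}(y,z)v(z)$ and $K_{d'}(y,z)dv(z)$ vanish. Moreover $K_d(y,z)v(z)$ does not depend on $z$, so by (4)
$$K_d(y,z)v(z)=v(y).\tag{5}$$
Thus each evaluation map $G(z):\Gamma\to\mathbb C^N$ is injective.

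Lemma 1 also gives $K_d(y,z)dv(z)=\sum_H v_H(y)\,d\log\alpha_H(z)$. The forms $d\log\alpha_H$ are linearly independent over $\mathbb C$. Hence each $v_H$ is a finite combination of columns of matrices $K_d(\cdot,z)$, and lies in $\Gamma$. Put $A_Hv=v_H$. Setting $z=y$ and using (4), we get
$$dG=G\sum_HA_H\,d\log\alpha_H.\tag{6}$$
It follows that the image of $G(y)$ is constant and that the $A_H$ satisfy the relations of $\mathfrak g$.

The group $B$ acts on $\Gamma$ through $W$, by $(gv)(y)=R(g)v(g^{-1}y)$, and $wA_Hw^{-1}=A_{wH}$. The image of $G$ is therefore $B$-stable, so it is all of $\mathbb C^N$. Identify $\Gamma$ with $\mathbb C^N$ by $G(\tilde x)$. We obtain a representation $\rho$ of $\mathfrak B[\mathbb C]$, and (2) gives $M_\rho=R$.

*The exponents.* By (5), $K_d(y,z)=G(y)G(z)^{-1}$, so the rows of $G^{-1}$ are regular. Along a generic ray approaching a generic point of $Z$, at distance $\varepsilon$, (3) gives $G=O(\varepsilon^{a_Z})$ and $G^{-1}=O(\varepsilon^{-b_Z})$. On this ray, (6) has a simple pole with residue $A_Z$. This proves the assertion on real parts. The eigenvalues of $A_H$ are real because $R$ is unitary. So $\rho$ has type $I$.

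*Uniqueness.* Let $R$ be arbitrary, and let $\rho$ be of type $I$ with $M_\rho=R$. Write $G$ for its solution of (6) with $G(\tilde x)=1$. No two eigenvalues of $A_H$ differ by a nonzero integer. By the local normal form at a simple pole, the columns of $G$ and the rows of $G^{-1}$ are regular.

The matrix $T=\sum A_H$ commutes with $\rho$, $G$ and $R$, and $G(\zeta\cdot y)=G(y)e^{\zeta T}$. It is diagonalizable because $e^{2\pi iT}=R(c)$. Consider an irreducible subrepresentation of $R$ inside the eigenspace $T=d$. It has nonzero regular sections of degree $d$, obtained by projecting columns of $G$. It has none of smaller degree, because $G^{-1}v$ is entire for $v$ regular. So $d$ depends only on the isomorphism class of this subrepresentation, and $T$ is determined by $R$.

If $G_1,G_2$ come from two choices of $\rho$, then $G_1^{-1}G_2$ is therefore entire of degree 0. It equals 1, and the two choices agree by (2) and (6). ∎

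### 2.3. Nearby representations

We also need the non-unitary representations close to $R$. Give $\mathcal R=\operatorname{Hom}(B,GL_N(\mathbb C))$ its reduced analytic structure. The antiholomorphic involution $\kappa(R')(g)=R'(g^{-1})^*$ fixes exactly the unitary representations.

**Proposition 2.** *On a neighbourhood of $R$ in $\mathcal R$ there is a holomorphic map $R'\mapsto\rho'$ with $M_{\rho'}=R'$, whose value at $R$ is the representation $\rho$ of Proposition 1.*

*Proof.* We use induction on $N$. Splitting by the spectral projectors of $R'(c)$, we may assume $R(c)$ scalar. The eigenvalues of $T$ are then $d+k$, for integers $k\geq0$, with multiplicities $N_k$ and $N_0>0$. Write $R'(c)=e^{2\pi iC}$ with $C$ close to $d$.

Choose a three-dimensional subspace $V'\ni x$ transverse to all flats. The map $\pi_1(X\cap V')\to P$ is onto [HL], and $X\cap V'$ has the same holonomy algebra as $X$. Let $\mu:Y\to\mathbb P(V')$ be the blow-up of all intersection points of the lines of the arrangement. The boundary divisor $D$ has normal crossings, with one component $D_Z$ for each flat of codimension 1 or 2. Fix $H_0=\operatorname{Ker}\alpha_0$ in $\mathcal H$. The space $\mathcal L=H^0(Y,\Omega^1(\log D))$ is spanned by the forms $d\log(\alpha_H/\alpha_0)$.

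After twisting by $\alpha_0^{-C}$, the local system of $R'$ descends to $Y\setminus D$. Let $\mathcal E(R')$ be its logarithmic extension [De] whose exponents along $D_Z$ are close to $I_Z$, or to $I_Z-d$ if $Z\subset H_0$. These intervals have length less than 1. So the required logarithms are uniquely determined and holomorphic in $R'$, and the $\mathcal E(R')$ form a holomorphic family of vector bundles.

Where a linear form $\ell$ does not vanish, $\alpha_0^{-d}G\,\ell^{d-T}$ is a frame of $\mathcal E(R)$. Indeed its logarithmic derivative has residues $A_Z$ or $A_Z-d$, to which Proposition 1 applies. Hence
$$\mathcal E(R)\simeq\bigoplus_k\mu^*\mathcal O(-k)^{N_k}.$$
This bundle has $H^1=0$ and $h^0=N_0$. For $k>0$ we have $H^0(\Omega^1(\log D)\otimes\mu^*\mathcal O(-k))=0$, since an element of $\mathcal L$ which vanishes along a generic line has no residues. Therefore the product map
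$$H^0(\mathcal E(R'))\otimes\mathcal L\longrightarrow H^0(\mathcal E(R')\otimes\Omega^1(\log D))\tag{7}$$
is bijective at $R'=R$.

By semicontinuity and base change, the spaces $\Gamma'=H^0(\mathcal E(R'))$ form a holomorphic bundle of rank $N_0$ near $R$. The map (7) stays injective, and the dimension of its target cannot increase. So it stays bijective.

Undo the twist, and let $G'(y):\Gamma'\to\mathbb C^N$ be evaluation. It is injective at $\tilde x$ for $R'$ near $R$. By (7) it satisfies an equation (6) with constant endomorphisms $A'_H$, holomorphic in $R'$. These satisfy the relations of $\mathfrak g$, so $G'$ extends to $\tilde X$. The extension is $P$-equivariant because $\pi_1(X\cap V')\to P$ is onto.

For $g\in B$, the function $R'(g)G'(g^{-1}y)$ satisfies (6) with permuted residues. As $I$ is $W$-invariant, its columns again define sections of $\mathcal E(R')$. Thus $W$ acts on $\Gamma'$. We have found a subrepresentation $U(R')=\operatorname{Im}G'$ of dimension $N_0$ which is a monodromy representation, and all these data are holomorphic in $R'$.

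Finally, $U(\kappa R')^\perp$ is $R'$-stable and depends holomorphically on $R'$. It is complementary to $U(R')$ at $R$, hence near $R$. We apply the induction hypothesis to it. ∎

If $R'\in\mathcal U_I$ is close to $R$, then $\rho'$ has type $I$. In particular the representation given by Proposition 1 depends continuously on $R\in\mathcal U_I$.

## 3. Euler derivations

### 3.1. Definitions

For each $H$ choose a braided reflection $\sigma_H$, and put $\ell_H=e_H^{-1}\log\sigma_H^{e_H}\in\widehat{\mathbb QB}$.

**Definition.** An *Euler derivation* over $k$ is a filtered derivation $\delta$ of $\widehat{kB}$ such that

- $\delta$ acts on $\operatorname{gr}_m$ as multiplication by $m$;
- $\Delta\delta=(\delta\otimes1+1\otimes\delta)\Delta$;
- for each $H$ there is a primitive element $q_H$ with $\delta\sigma_H=\sigma_H\ell_H+[q_H,\sigma_H]$.

These conditions are affine-linear and defined over $\mathbb Q$. The fundamental condition for $M$ shows that $\delta_M=M^{-1}\partial M$ is an Euler derivation over $\mathbb C$. Applying to its coefficients a $\mathbb Q$-linear map $\mathbb C\to\mathbb Q$ which fixes 1, we get one over $\mathbb Q$.

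For an Euler derivation $\delta$, the algebra $\widehat{kB}$ is the product of the eigenspaces of $\delta$. This gives a unique Hopf isomorphism $\Phi_\delta:\widehat{kB}\to\mathfrak B(k)$ which is the identity on the associated graded algebras and satisfies $\Phi_\delta\delta=\partial\Phi_\delta$.

**Lemma 3.** *The morphism $\Phi_\delta$ satisfies the fundamental condition.*

*Proof.* The solution of $\partial a=\Phi_\delta(q_H)a$ with constant term 1 is grouplike, because $\Delta a$ and $a\otimes a$ satisfy the same equation. Put $y=a^{-1}\Phi_\delta(\sigma_H)a$ and $\ell=e_H^{-1}\log y^{e_H}$. Then $\partial y=y\ell$. Since $y$ and $\ell$ commute, $\partial\ell=\ell$ and $\partial(ye^{-\ell})=0$. Hence $\ell=t_H/e_H$ and $ye^{-\ell}=s_H$. ∎

For $m\ge1$, let $\mathcal T_m(k)$ be the space of derivations $D$ of $\mathfrak B[k]$ of degree $m$ which are compatible with $\Delta$ and such that, for each $H$, some $q\in\mathfrak g[k]$ satisfies
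$$Dt_H=[q,t_H],\qquad Ds_H=[q,s_H].$$
This is a finite-dimensional space defined over $\mathbb Q$. The elements $t_H$ and $s_H$ generate the same closed subalgebra as $s_H\exp(t_H/e_H)$. So, by Lemma 3, if $\delta$ is one Euler derivation over $k$, then all of them are given by
$$\delta+\Phi_\delta^{-1}\Big(\sum_{m\geq1}D_m\Big)\Phi_\delta,\qquad D_m\in\mathcal T_m(k).\tag{8}$$

### 3.2. Convergence

**Lemma 4.** *Let $D=\partial+\sum_{j\ge1}D_j$, where $D_j$ is a derivation of degree $j$ whose values on the generators $t_H$ and $w$ have norm at most $K^j$. Let $F$ be the automorphism of $\mathfrak B(\mathbb C)$ which is the identity on the associated graded algebra and satisfies $FD=\partial F$. Then the values of $F$ and $F^{-1}$ on the generators have radius at least $1/(eK)$.*

*Proof.* The components of degree $m$ of $F$ and of $F'=F^{-1}$ satisfy
$$mF_m=\sum_{j\geq1}F_{m-j}D_j,\qquad mF'_m=-\sum_{j\geq1}D_jF'_{m-j}.$$
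On elements of degree $k$, the norm of $D_j$ is at most $(k+1)K^j$. This is the coefficient with which $K^jz^{j+1}\,d/dz$ acts on $z^{k+1}$. So both recursions are majorized by the scalar recursions obtained by this replacement, with positive signs.

The solutions of the scalar recursions are the substitutions $z\mapsto\phi(z)$ and $z\mapsto\psi(z)$, tangent to the identity, with
$$z\phi'=\frac{\phi}{1-K\phi},\qquad z\,\frac{1-2Kz}{1-Kz}\,\psi'=\psi .$$
Thus $\phi e^{-K\phi}=z$ and $\psi=z(1-2Kz)^{-1/2}$. Their radii are $1/(eK)$ and $1/(2K)$. ∎

Let $\delta_{\mathbb R}=\frac12(\delta_M+\bar\delta_M)$. It is a real Euler derivation. Denote the associated morphism by $\Phi_{\mathbb R}$.

**Proposition 3.** *We have $\Phi_{\mathbb R}=F_0M$, where $F_0$ and $F_0^{-1}$ take convergent values on the generators.*

*Proof.* Put $\Theta=\bar MM^{-1}$. The series $y_H=e_HM(\ell_H)=t_H+\cdots$ are convergent. Lift them to convergent series in the free associative algebra on the $t_H$. The inverse function theorem, proved by majorants, gives convergent noncommutative series $Q_H$ with $t_H=Q_H(y)$. Hence $\Theta(t_H)=Q_H(\bar y)$ converges.

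If $M(g)=aw$ with $a\in\exp\mathfrak g(\mathbb C)$, then $\Theta(w)=\Theta(a)^{-1}\bar aw$ converges too. So $\Theta$ preserves convergent series, and so does $\Theta^{-1}=\bar\Theta$. Lemma 4 now applies to
$$M\delta_{\mathbb R}M^{-1}=\tfrac12(\partial+\Theta^{-1}\partial\Theta).\qquad∎$$

**Proposition 4.** *There is a rational Euler derivation whose morphism is $\Phi=F_1\Phi_{\mathbb R}$, where $F_1$ is a real Hopf automorphism and the values of $F_1^{\pm1}$ on the generators have radius greater than $2\pi$.*

*Proof.* We construct inductively rational Euler derivations $\delta_m$ and elements $D_j\in\mathcal T_j(\mathbb R)$ such that
$$\delta_{\mathbb R}+\Phi_{\mathbb R}^{-1}\Big(\sum_{j<m}D_j\Big)\Phi_{\mathbb R}-\delta_m$$
raises the filtration by at least $m$. Start with any rational $\delta_1$.

By (8), this difference induces on the associated graded algebra an element $D\in\mathcal T_m(\mathbb R)$. Choose $D'\in\mathcal T_m(\mathbb Q)$ so that $D_m=D'-D$ has norm at most $20^{-m}$ on the generators. Then put $\delta_{m+1}=\delta_m+\Phi_{\delta_m}^{-1}D'\Phi_{\delta_m}$.

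The $\delta_m$ converge for the filtration to a rational Euler derivation, equal to $\Phi_{\mathbb R}^{-1}(\partial+\sum D_j)\Phi_{\mathbb R}$. Apply Lemma 4 with $K=1/20$, noting that $20/e>2\pi$. ∎

By the fundamental condition, $F_0^{\pm1}$ and $F_1^{\pm1}$ send each $t_H$ to a formal conjugate of $t_H$. Composing $\rho$ with one of them, within its radius, therefore does not change the characteristic polynomial of $\rho(t_H)$.

## 4. Existence of the unitary correspondence

### 4.1. The Euler flow

Let $R\in\mathcal U_I$. With the notation of Proposition 2, define near $R$ a holomorphic vector field on $\mathcal R$ by
$$E(R')(g)=\frac d{du}\Big|_{u=1}M_{\rho'_u}(g)=\rho'(\partial M(g)).$$
At each point it is the velocity of a curve in $\mathcal R$. Hence a local holomorphic extension of $E$ to the ambient product of copies of $GL_N(\mathbb C)$ preserves the ideal of $\mathcal R$, and its flow preserves $\mathcal R$. The same holds for $\xi=\frac12(E+\kappa_*E)$.

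The real flow of $\xi$ commutes with $\kappa$, so it preserves unitarity. At unitary points,
$$\xi(R)(g)=\tfrac12\big(E(R)(g)+E(R)(g^{-1})^*\big).\tag{9}$$
Admissibility is an open condition. By the uniqueness in Proposition 1, applied to slightly larger intervals, these local fields agree on the unitary representations near $\mathcal U_I$. Denote their flow at time $\log u$ by $\varphi_u$.

Let $\gamma$ be a meridian around $H$, and use the branch of the logarithm given by $I_H$. The functions
$$f_k(R')=\operatorname{tr}(\log R'(\gamma))^k=\operatorname{tr}\rho'(t_H)^k$$
satisfy $Ef_k=kf_k$ and $f_k\circ\kappa=(-1)^k\bar f_k$. Hence $\xi f_k=kf_k$. In other words, $\varphi_u$ multiplies all local exponents by $u$.

Since $\mathcal U_I$ is compact, $\varphi_u(R)$ exists as long as the multiplied exponents remain in $I$. For $0<\varepsilon\le1$ we thus obtain a $U_N$-equivariant homeomorphism
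$$\varphi_\varepsilon:\mathcal U_I\to\mathcal U_{\varepsilon I}.$$
Locally, this map and its inverse are finite composites of flows of holomorphic fields. So they preserve real-analytic paths.

### 4.2. The real morphism

Let $\rho\in\mathcal V_I$. For small $u>0$, uniformly in $\rho$, the representation $R_u=\rho_u\circ\Phi_{\mathbb R}$ is defined, and it is unitary by (1). It equals $M_{\rho_u\circ F_0}$, and $\rho_u\circ F_0$ has type $uI$. So $\rho_u\circ F_0$ is the representation attached to $R_u$ by Proposition 1. Therefore
$$E(R_u)(g)=\rho_uF_0\,\partial M(g)=\rho_u\Phi_{\mathbb R}(\delta_Mg).$$
Now $\Phi_{\mathbb R}$ is real, and $\Phi_{\mathbb R}$ and $\delta_M$ commute with the antipodes. Hence (1) gives
$$E(R_u)(g^{-1})^*=\rho_u\Phi_{\mathbb R}(\bar\delta_Mg).$$
By (9),
$$\xi(R_u)(g)=\rho_u\Phi_{\mathbb R}(\delta_{\mathbb R}g)=\rho_u(\partial\Phi_{\mathbb R}(g))=u\frac d{du}R_u(g).$$
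So $R_u$ is a trajectory of the flow. Consequently
$$\widehat\Phi_{\mathbb R}(\rho)=\varphi_\varepsilon^{-1}(\rho_\varepsilon\circ\Phi_{\mathbb R})$$
does not depend on the small number $\varepsilon$. It defines a continuous equivariant map $\mathcal V_I\to\mathcal U_I$ which preserves real-analytic paths.

**Proposition 5.** *The map $\widehat\Phi_{\mathbb R}$ is a homeomorphism.*

*Proof.* By Proposition 1, $\rho_\varepsilon\circ\Phi_{\mathbb R}$ determines $\rho_\varepsilon\circ F_0$. Since $F_0^{-1}$ converges, it determines $\rho_\varepsilon$. This proves injectivity. The argument applies to all sufficiently small representations of type $I$, skew-Hermitian or not.

Let $R\in\mathcal U_I$, and write $\varphi_\varepsilon(R)=M_{\rho'}$ with $\rho'$ of type $\varepsilon I$. As $\varepsilon\to0$, every limit point of $\varphi_\varepsilon(R)$ is trivial on the meridians, so it factors through $W$. By the continuity noted after Proposition 2, $\rho'(t_H)\to0$ and $\rho'(W)$ stays bounded. Thus $\tau=\rho'\circ F_0^{-1}$ is defined for small $\varepsilon$. It has type $\varepsilon I$, and $\tau\circ\Phi_{\mathbb R}=\varphi_\varepsilon(R)$.

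The representation $\tau^\dagger(a)=\tau(S\bar a)^*$ is also small and of type $\varepsilon I$. It satisfies
$$\tau^\dagger\circ\Phi_{\mathbb R}=\kappa(\varphi_\varepsilon(R))=\varphi_\varepsilon(R).$$
Hence $\tau^\dagger=\tau$. So $\tau_{1/\varepsilon}$ belongs to $\mathcal V_I$, and its image is $R$. A continuous bijection of compact spaces is a homeomorphism. ∎

### 4.3. Proof of the theorem

Let $\Phi=F_1\Phi_{\mathbb R}$ be the morphism of Proposition 4. It is rational and convergent, and it satisfies the fundamental condition.

Let $\rho\in\mathcal V_I$. Since $I_H\subset(-1,1)$, we have $\|\rho(t_H)\|<2\pi$, so $\rho\circ F_1^{\pm1}$ are defined. They belong to $\mathcal V_I$, by (1) and the remark after Proposition 4. The two operations are inverse to each other on $\rho_u$ for small $u$, hence for all $u\in[0,1]$ by analyticity. So $\rho\mapsto\rho\circ F_1$ is an equivariant homeomorphism of $\mathcal V_I$.

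The path $u\mapsto\widehat\Phi_{\mathbb R}(\rho_u\circ F_1)$ is real-analytic on $[0,1]$ and equals $\rho_u\circ\Phi$ near 0. This proves (1). Its endpoint is $\widehat\Phi_{\mathbb R}(\rho\circ F_1)$, so (2) follows from Proposition 5. ∎

## 5. Appendix: Coxeter groups and optimality

Let $W$ be an irreducible Coxeter group of rank at least 2, with labels $m_{ij}$ and Artin generators $\sigma_i$. Let all the intervals have length $\theta$. An irreducible group of rank $r$ has $rh/2$ reflections, and the components of its parabolic subgroups have Coxeter number at most $h$. So admissibility means $\theta<\min(2/h,1/m)$. Outside the dihedral types and $A_3,A_4,B_3$, one has $h\geq2m$.

### 5.1. The bound $2/h$

The following positivity argument is that of Wenzl [We], as used in [M1].

**Proposition 6.** *Let $\rho$ extend the reflection representation of $W$ by $\rho(t_H)=i\pi\theta\,s_H$, so that its exponents are $\pm\theta/2$. Let $\Phi$ be any real morphism satisfying the fundamental condition. If $\rho_u\circ\Phi$ converges near 0 and continues analytically along $[0,1]$, then $\theta\le2/h$.*

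*Proof.* We may assume $\theta<1$. Put $q=e^{i\pi u\theta/2}$. For small $u$ the representation is unitary, and $\sigma_i$ acts as $q-(q+q^{-1})P_i$, where $P_i$ is an orthogonal projector of rank one. The two-dimensional representations of dihedral Hecke algebras are listed in [GP, Theorem 8.3.1]. From this list and continuity at $u=0$ we get, for $i\neq j$,
$$\operatorname{tr}(P_iP_j)=\frac{\cos^2(\pi/m_{ij})}{\cos^2(\pi u\theta/2)}.$$
All these identities persist up to $u=1$.

The Coxeter graph is a tree. So at $u=1$ we can choose unit vectors in the images of the $P_i$ whose mutual inner products are $-\cos(\pi/m_{ij})/\cos(\pi\theta/2)$. The least eigenvalue of their Gram matrix is $1-\cos(\pi/h)/\cos(\pi\theta/2)$. It must be nonnegative, so $\theta\le2/h$. ∎

For $W=\mathfrak S_n$ with $n\ge5$, surjectivity already fails at $\theta=2/n$. The Gram matrix above is then positive semidefinite of rank $n-2$, and the same formulas define a non-abelian element of $\mathcal U_I$ of dimension $n-2$. In a representation of $\mathfrak B[\mathbb C]$ of this dimension, however, the alternating group acts trivially. All the $t_H$ then have the same image, and the representation is abelian.

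### 5.2. The bound $1/m$

Let $W$ be dihedral with $m$ odd, and take $I_H=[0,\theta]$ with $1/m<\theta<1$. There are non-commuting $a,b\in SU_2$ with eigenvalues $e^{\pm i\pi\theta/2}$ such that $ab$ has eigenvalues $e^{\pm i\pi/m}$. Choose $J\in SU_2$ with $J^2=-1$ and $JaJ^{-1}=b$. Then $(aJ)^2=-ab$, so $(aJ)^m=\pm1$. This implies the braid relation of length $m$ between $a$ and $b$.

Sending the Artin generators to $e^{i\pi\theta/2}a$ and $e^{i\pi\theta/2}b$ gives a non-abelian $R\in\mathcal U_I$ in which $\sigma_1$ has eigenvalues $1$ and $e^{i\pi\theta}$. Suppose $R$ were the endpoint of a path as in the theorem, for some $\rho\in\mathcal V_I$. These would then be the eigenvalues of $\rho(s_H)\exp(\rho(t_H)/2)$, which forces $\rho(W)=1$. All the $\rho(t_H)$ would be equal and $R$ would be abelian, a contradiction.

So the bound $1/m$ is optimal for $m$ odd. Pulling back the example with $m=3$ along the usual surjection from the four-strand to the three-strand braid group gives the same conclusion in type $A_3$.
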